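\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bC}{\mathbf C}
\newcommand{\orb}{\mathrm{orb}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\title{Orbifold Chern characters and the hyperk\"ahler resolution conjecture}
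\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ruan's hyperk\"ahler resolution conjecture and its motivic refinement by Fu, Tian, and Vial: the orbifold product of a holomorphic symplectic orbifold agrees with the ordinary product on any locally projective crepant resolution. The isomorphism is built from leading terms of orbifold Chern characters. Deformation to the normal cone reduces its multiplicativity to linear quotients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The McKay Correspondence, Orbifold Products, and the Symplectic Setting}

For a finite group $G\subset \mathrm{SL}_2(\C)$, the exceptional curves in the minimal resolution of $\C^2/G$ are as numerous as the nontrivial conjugacy classes of $G$. In higher dimensions, the McKay correspondence compares a crepant resolution $\pi\colon Y\to X$ of the coarse space of an orbifold $\cX$ with the inertia orbifold $I\cX$. The points of $I\cX$ are the pairs $(x,g)$ with $g$ in the stabilizer $G_x$.

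Chen and Ruan \cite{CR} defined a product on the cohomology of $I\cX$, with degrees shifted by twice the age. The resulting ring $H^*_\orb(\cX)$ usually differs from $H^*(Y)$, and the difference is expected to come from Gromov--Witten invariants of the contracted curves. A holomorphic symplectic form makes these invariants vanish. Ruan's \emph{hyperk\"ahler resolution conjecture} \cite{Ruan} predicts that in this case
\begin{equation}\label{eq:ruan}
H^*_\orb(\cX,\C)\cong H^*(Y,\C)\quad\text{as graded rings.}
\end{equation}
The orbifold product also exists on Chow groups \cite{AGV}. Jarvis, Kaufmann, and Kimura \cite{JKK} conjectured the analogues of \eqref{eq:ruan} for Chow rings and $K$-theory. Fu, Tian, and Vial \cite{FTV} conjectured an isomorphism of algebra objects in the category of Chow motives, which implies all of these for projective global quotients.

The earlier global results known to us concern particular families. For Hilbert schemes of points on K3 and abelian surfaces, \eqref{eq:ruan} was proved by Fantechi--G\"ottsche \cite{FG} and Uribe \cite{Uribe}, using the work of Lehn--Sorger \cite{LS}. Matsumura \cite{Mat} treated symmetric products of quotient surfaces. The motivic statement was proved for Hilbert schemes of abelian surfaces and generalized Kummer varieties \cite{FTV}, for Hilbert schemes of K3 surfaces \cite{FT2}, and in dimension two \cite{FT1}. In another direction, Ginzburg and Kaledin \cite{GK} proved \eqref{eq:ruan} for linear quotients $V/G$.

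\subsection{Context and purpose}

Our aim is to treat arbitrary symplectic orbifolds. The linear case does not imply the general one by gluing. The orbifold product involves Euler classes of obstruction bundles and classes of intersections of fixed loci. In positive degree, all of these vanish on a linear chart.

We take our method from Ma, Tang, Tseng, and Wei \cite{MTTW}. Building on \cite{BSW}, they attach to a coherent sheaf on an orbifold a Chern character on the inertia orbifold, and they prove a Riemann--Roch formula for embeddings. Their proof separates the contribution of the stabilizers, which is an identity of finite group characters, from that of the normal geometry, which is handled by deformation to the normal cone. We apply this method to the McKay kernel. The leading term of its orbifold Chern character is a correspondence between $I\cX$ and $Y$. Deformation to the normal cone expresses the failure of multiplicativity by universal characteristic classes, and these are computed from characters of the stabilizers. We need the Chern character only on linear charts, where its properties are classical, so the analysis in \cite{MTTW} is not used.

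\subsection{Main results}

Orbifolds are assumed to have trivial generic stabilizer.

\begin{thm}\label{thm:coh}
Let $\cX$ be a complex orbifold with a holomorphic symplectic form, and let $\pi\colon Y\to X$ be a crepant resolution that is projective locally over $X$. There is a cycle $\Theta$ on $Y\times_XI\cX$, with complex coefficients, which induces an isomorphism of graded rings $H^*_\orb(\cX,\C)\cong H^*(Y,\C)$.
\end{thm}

The condition on $\pi$ holds whenever $Y$ is K\"ahler. Indeed $R^1\pi_*\cO_Y=R^2\pi_*\cO_Y=0$, so near a fiber a K\"ahler class can be perturbed to a rational one. Thus Theorem \ref{thm:coh} contains Ruan's conjecture.

\begin{thm}\label{thm:mot}
If $\cX$, its symplectic form, and $\pi$ are algebraic, then $\Theta$ is algebraic and induces an isomorphism of graded rings $CH^*_\orb(\cX)_\C\cong CH^*(Y)_\C$. If moreover $X$ and $Y$ are projective, then $\Theta$ is an isomorphism of algebra objects from the orbifold motive of $\cX$ to the motive of $Y$, in the category of Chow motives with complex coefficients.
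\end{thm}

This contains the conjecture of \cite{FTV}. For projective global quotients, the $K$-theoretic conjecture of \cite{JKK} follows by applying the multiplicative Chern character constructed there.

\subsection{Construction and proof strategy}

Since $\pi$ is semismall, cycles of top dimension on $Y\times_XI\cX$ can be specified locally. Such a cycle transports the small diagonal of $Y^3$ to a class on $(I\cX)^3$. We show that this class is a sum, over the strata of $\cX$, of universal polynomials evaluated on normal bundles. It then suffices to compare these polynomials with their orbifold counterparts on the Lie algebra of a torus $T$ of symplectic symmetries of $V/G$.

When $T$ has isolated fixed points, a Koszul--Dirac operator relates the Chern character of the McKay kernel at these points to the irreducible characters of $G$. The comparison becomes Frobenius's formula. When $T$ is trivial and $\dim V=4$, we use Atiyah classes. By the known classification of resolvable quotients in dimension at least six, only wreath products remain. Their polynomials are extracted from Hilbert schemes of surfaces. The classification is incomplete in dimension four, and our argument covers the undecided groups as well.

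\subsection{Outlook and organization}

The universal formula needs no global symplectic form, so it may also be useful when quantum corrections are present. We do not address that case.

Section \ref{sec:review} collects the background. Section \ref{sec:cone} proves the universal formula. Sections \ref{sec:procesi} and \ref{sec:wreath} contain the local computations. Section \ref{sec:main} proves Theorems \ref{thm:coh} and \ref{thm:mot}, and Section \ref{sec:example} gives an example.

\section{A review of orbifold products and symplectic resolutions}\label{sec:review}

We treat two settings together. In the algebraic one, orbifolds are smooth separated Deligne--Mumford stacks of finite type over $\C$, local projectivity refers to the \'etale topology, and $A_k=CH_k\otimes\C$ \cite{Vis}. In the analytic one, $A_k=H^{BM}_{2k}(-,\C)$. We identify $A_*$ of a stack with that of its coarse space by pushforward, so $\int_{BG}1=1/|G|$. Equivariant groups are defined by finite-dimensional approximations to the Borel construction \cite{EdG}.

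\subsection{The orbifold product}

For $g\in G_x$, let $E_\varphi\subset T_x\cX$ be the eigenspace with eigenvalue $e^{2\pi i\varphi}$, where $0\le\varphi<1$. Put $L_g=\sum\varphi E_\varphi$. The rank of $L_g$ is $\age(g)$. Let $I_2\cX$ be the stack of tuples $(x,g_1,g_2,g_3)$ with $g_1g_2g_3=1$, and let $p_j\colon I_2\cX\to I\cX$ be the three projections. The obstruction bundle has rational class
\begin{equation}\label{eq:obs}
R=(T\cX)^{g_1,g_2}-T\cX+L_{g_1}+L_{g_2}+L_{g_3}
\end{equation}
by \cite{JKK}. With $\iota(x,g)=(x,g^{-1})$, the product is $\alpha\star\beta=\iota_*p_{3*}(p_1^*\alpha\cdot p_2^*\beta\cdot e(R))$. Let $B$ be the coarse space of $I\cX\times_XI\cX\times_XI\cX$. The product is encoded by
\[
c^\orb=(p_1,p_2,p_3)_*e(R)\in A_*(B).
\]

\subsection{Local models}

\begin{defi}
A \emph{model} is a triple $(V,G,Y)$, where $G\subset\mathrm{GL}(V)$ is a finite group preserving some symplectic form, $V^G=0$, and $Y\to V/G$ is a projective crepant resolution.
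\end{defi}

We write $\dim V=2n$, and $F\subset Y$ for the fiber over the origin. Here $\age(g)=\frac12\operatorname{codim}V^g$. Elements of age $1$ are \emph{reflections}, and elements of age $n$ are \emph{cuspidal}. A \emph{parabolic} subgroup is the stabilizer of a vector. Let $Z$ be the centralizer of $G$ in $\mathrm{GL}(V)$, which is connected, and let $T$ be a maximal torus of $Z\cap\mathrm{Sp}(V)$. The fundamental class of the sector of a conjugacy class $C$ is denoted by $e_C$ and identified with $\sum_{g\in C}g$. In $H^*_\orb([V/G])$, one multiplies in $\C G$ and keeps the terms for which the ages add.

\begin{thm}\label{thm:facts}
Let $(V,G,Y)$ be a model.
\begin{enumerate}
\item The resolution is semismall, and $F$ is isotropic \cite{Kal06}.
\item $H^*(Y)=H^*(F)$ is even, and $\dim H^{2k}(Y)$ is the number of conjugacy classes of age $k$. There is a natural bijection between cuspidal classes and $n$-dimensional components of $F$ \cite{Kal02}.
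\item $G$ is generated by reflections \cite{Ver}. Hence $(V,G)$ is canonically a product of symplectically irreducible pairs.
\item If $(V,G)$ is symplectically irreducible, then by \cite{GK,Gor,Bel,BS16,BST1,BST2} it is one of the following:
\begin{enumerate}
\item a subgroup of $\mathrm{SL}_2(\C)$, or $\fS_k$ acting on $\C^{k-1}\otimes\C^2$;
\item $\Gamma\wr\fS_n$ acting on $(\C^2)^n$, with $1\ne\Gamma\subset\mathrm{SL}_2(\C)$ and $n\ge2$;
\item the complex reflection group $G_4$ acting on $\C^2\oplus(\C^2)^*$;
\item a group not listed above which acts irreducibly on $V=\C^4$.
\end{enumerate}
\end{enumerate}
\end{thm}

For a symplectically irreducible pair, either $V$ is irreducible and $T=1$, or $V=\fh\oplus\fh^*$ and $T=\C^*$ acts with weights $1$ and $-1$.

\begin{defi}
A pair $(\cX,Y)$ is \emph{admissible} if each $G_x$ preserves a symplectic form on $N_x=T_x\cX/(T_x\cX)^{G_x}$, and $Y\to X$ is a locally projective crepant resolution.
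\end{defi}

\begin{lemma}\label{lem:local}
Near each point $x$, an admissible pair is analytically the product of a smooth germ and a canonically determined model $(N_x,G_x,Y_x)$. The group $Z$ acts on every model. A model for a product of pairs $(V,G)$ is a product of models.
\end{lemma}
\begin{proof}
Choose a linear chart at $x$. The exceptional divisors $E_C$ correspond to the monomial valuations $v_C$ of the classes $C$ of reflections \cite{IR}. These valuations do not depend on the chart. Quotient singularities are $\mathbb Q$-factorial, so some divisor $-\sum d_CE_C$ is relatively ample. After scaling the $d_C$, the resolution is the blow-up of
\[
J=\{f: v_C(f)\ge d_C\text{ for all }C\}.
\]
This ideal is generated by homogeneous polynomials on $N_x$. Its blow-up on $N_x/G_x$ is smooth and crepant near the central fiber, and hence everywhere by scaling. The ideal is $Z$-invariant. For a product of groups, it is the product of the corresponding ideals on the factors.
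\end{proof}

For a parabolic subgroup $K$, the model at a vector with stabilizer $K$ is called a \emph{slice}. Since $\fS_k$ has one class of reflections, it has only one model, given by the Hilbert scheme.

Let $d=\dim X$. By semismallness, the part of $Y\times_XI\cX$ over a stratum of codimension $2k$ has dimension at most $d-k$. On a sector of age $a$, the dimension is therefore at most $d-a$, and components of that dimension dominate the sector.

\begin{defi}
A \emph{marking} of $(\cX,Y)$ is a cycle $\Theta$ on $Y\times_XI\cX$ with complex coefficients, which has dimension $d-a$ over each sector of age $a$ and is the graph of $\pi$ over the untwisted sector.
\end{defi}

A marking amounts to the choice of an $n$-cycle on $F$ for each cuspidal class of each local model, locally constant along the strata. This description does not depend on charts, because rescaling joins a change of chart to its derivative. In particular, a marked pair is locally the product of a marked model and a smooth germ. Top-dimensional correspondences of this kind were used in \cite{dCM}.

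\subsection{Flops and Weyl groups}\label{subsec:flop}

We recall results of Namikawa \cite{Nam10,Nam11,Nam15}; see also \cite[Section 2]{BPW}. A model $Y$ has a universal Poisson deformation $\cY\to H^2(Y,\C)$. This family is differentiably trivial, with a fiberwise $T$-action and a commuting contracting $\C^*$-action. It is a projective simultaneous resolution of its affinization $\mathcal M$, and $\cY\to\mathcal M$ is an isomorphism on general fibers. Another model $(V,G,Y')$ gives the same $\mathcal M$, and the two deformations agree along the common open subset of $Y$ and $Y'$.

The group $H^2(Y,\C)$ has the exceptional divisors as a basis. It is the sum, over the strata of codimension two, of the monodromy invariants in $H^2$ of the surface slices. For each such stratum, take the centralizer of the monodromy in the Weyl group of the slice. The product $W$ of these groups acts on $\mathcal M$, covering its action on $H^2(Y,\C)$.

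Each $w\in W$ thus gives a birational map $\cY\dashrightarrow\cY'$. As in \cite{Rie}, we specialize its graph to the central fiber and obtain a $2n$-cycle $\Phi_w$ on $Y'\times_{V/G}Y$. It acts by parallel transport through a general fiber. Hence it gives a ring isomorphism $H^*_T(Y)\to H^*_T(Y')$, which acts as $w$ on $H^2(Y)$. It preserves intersection numbers with compact cycles. If $V^T=0$, the fixed loci are proper over the base, so it also preserves integrals defined by localization.

\section{Triple products and deformation to the normal cone}\label{sec:cone}

In this section we reduce the multiplicativity of a marking to a condition on its marked models.

\subsection{The universal formula}

Let $\Theta$ be a marking of an admissible pair, and let $\Delta\colon Y\to Y^3$ be the diagonal. Pushing forward along the proper map that forgets $Y$, we define
\[
c(\Theta)=\mathrm{pr}_*\Delta^!(\Theta\times\Theta\times\Theta)\in A_*(B).
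\]
By functoriality of Gysin maps, $c(\Theta)$ commutes with smooth base change on $X$ and with restriction to a fiber of a locally trivial family of marked pairs.

Let $\Sigma$ be the stack of triples $(x,K,\bC)$, where $K\subset G_x$ is parabolic and $\bC=(C_1,C_2,C_3)$ is a triple of conjugacy classes of $K$. Its charts are the fixed loci of the groups $K$, so it is smooth. There is a proper map $j\colon\Sigma\to B$. The fibers of $N=T\cX/(T\cX)^K$ underlie a locally trivial family of marked models on $\Sigma$.

By a \emph{rule} $\Pi$ we mean an assignment of a $Z$-invariant polynomial $\Pi(M;\bC)$ on $\Lie Z$ to every marked model $M$ and triple $\bC$, compatible with isomorphisms. The automorphism group of $(M,\bC)$ has identity component $Z$. A rule therefore defines a characteristic class $\Pi(N)\in A^*(\Sigma)$. For example, put
\[
\Pi^\orb(M;\bC)=\sum e_Z(R),
\]
summed over all $g_j\in C_j$ with $g_1g_2g_3=1$ and $V^{g_1,g_2}=0$. Sorting the points of $I_2\cX$ by the smallest parabolic subgroup containing $g_1$ and $g_2$ gives
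\begin{equation}\label{eq:orbuniv}
c^\orb=j_*\Pi^\orb(N).
\end{equation}
The next theorem is the analogous statement on $Y$. For Hilbert schemes, universality results of this type go back to \cite{EGL,LQW}.

\begin{thm}\label{thm:univ}
There is a rule $\Pi$ such that $c(\Theta)=j_*\Pi(N)$ for every marked admissible pair. The polynomial $\Pi(M;\bC)$ is homogeneous of degree $\sum\age(C_j)-2n$. It is determined recursively by the $Z$-equivariant identity
\begin{equation}\label{eq:rec}
\int_Y\prod_{j=1}^3\Theta(e_{C_j})=\frac1{|G|}\sum_{K}\ \sum_{\bC'}\frac{\Pi(M_K;\bC')}{e_Z(V^K)}.
\end{equation}
Here $K$ runs over the parabolic subgroups, $M_K$ is the marked slice, and $\bC'$ runs over triples of classes of $K$ with $C'_j\subset C_j$. The rule is multiplicative under products of marked models.
\end{thm}
\begin{proof}
We use induction on the largest dimension $2n$ of a local model. For $n=0$, take $\Pi=1$. The inductive hypothesis also holds equivariantly, since approximations to the Borel construction have the same local models.

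\emph{Step 1: a linear model of dimension $2n$.} Subtract from $c(\Theta)\in A^Z_*(B)$ the terms with $K\ne G$. By induction the difference vanishes away from the origin. It is therefore pushed forward from the fiber of $B$ over the origin, which is the finite set of triples $\bC$. Write its coefficients as $\Pi(M;\bC)/|G|$. Integration by localization gives \eqref{eq:rec}. This shows that the coefficients are unique and compatible with isomorphisms. Their degree follows by counting dimensions. Parabolic subgroups of a product are products, so \eqref{eq:rec} also gives multiplicativity.

Now let $\cX$ have local models of dimension at most $2n$, and put $\epsilon(\cX)=c(\Theta)-j_*\Pi(N)$. The points whose model has dimension $2n$ form a smooth closed substack $\mathcal D$. Let $\mathcal N$ be the total space of its normal bundle, with the fiberwise resolution and marking.

\emph{Step 2: the normal bundle.} We claim that $\epsilon(\mathcal N)=0$, equivariantly for the scaling action of $\C^*$. Pullback along a finite \'etale cover of the coarse space of $\mathcal D$ is injective. After such a pullback, the coarse space of $\mathcal N$, its resolution, and its space $B_{\mathcal N}$ are the bundles associated with a linear model and a principal $Z/(Z\cap G)$-bundle. Then $\epsilon(\mathcal N)$ is pulled back from the equivariant class that vanishes by Step 1. The finite group $Z\cap G$ does not affect equivariant groups with complex coefficients.

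\emph{Step 3: deformation.} Let $\cX'\to\mathbb A^1$ be the deformation to the normal cone of $\mathcal D$, with its $\C^*$-action. Its fibers over $1$ and $0$ are $\cX$ and $\mathcal N$. A chart $V\times\C^m$ on $\cX$ gives a chart $V\times\C^m\times\mathbb A^1$ on $\cX'$. The ideals $J$ of Lemma \ref{lem:local} do not depend on the chart, so the resolution and marking extend to $\cX'$, with the same models.

Let $B_{\mathcal D}$ be the part of $B$ over $\mathcal D$. By induction, $\epsilon(\cX')$ vanishes equivariantly away from $\mathcal D\times\mathbb A^1$. So it is the pushforward of a class
\[
\gamma\in A_*^{\C^*}(B_{\mathcal D}\times\mathbb A^1)\cong A_*(B_{\mathcal D})[u].
\]
Restricting to $0$ and using Step 2, we find that $\gamma$ maps to zero in $A_*^{\C^*}(B_{\mathcal N})$.

A point of $B_{\mathcal N}$ over $x\in\mathcal D$ determines three conjugacy classes of $G_x$. Thus $B_{\mathcal N}$ has a finite map to the coarse space of the pullback of $\mathcal N$ to $B_{\mathcal D}$, and this map restricts to the zero section on $B_{\mathcal D}$. The self-intersection formula gives $e_{\C^*}(N)\gamma=0$. The leading coefficient of $e_{\C^*}(N)$ in $u$ is a nonzero constant, so $\gamma=0$. Restriction to $1$ now gives $\epsilon(\cX)=0$.
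\end{proof}

\subsection{A criterion for multiplicativity}

\begin{defi}
A marked model is \emph{good} if it and all its slices satisfy $\Pi=\Pi^\orb$ on $\Lie T$, for all triples $\bC$.
\end{defi}

Products of good models are good. Identity \eqref{eq:rec} has an orbifold counterpart by \eqref{eq:orbuniv}, which gives the following two tests.

\begin{lemma}\label{lem:test}
Suppose that all proper slices of a marked model are good.
\begin{enumerate}
\item If $V^T=0$ and $\Theta$ preserves the $T$-equivariant triple integrals of the classes $e_C$, the model is good.
\item Let $T=1$ and $n\le2$. Suppose that $\Theta$ preserves the pairing of cuspidal classes. If $n=2$, suppose also that $\Theta(a)\Theta(b)=\Theta(a\star b)$ for $a,b$ of age one. Then the model is good.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the denominators in \eqref{eq:rec} are nonzero on $\Lie T$, and $T$ acts symplectically on each slice. The terms with $K\neq G$ therefore agree with their orbifold counterparts, and so does the remaining term. In (2), only polynomials of degree zero matter. Up to order, the ages are $(1,1,0)$ for $n=1$, and $(2,2,0)$ or $(2,1,1)$ for $n=2$. One class is cuspidal, so only $K=G$ contributes to \eqref{eq:rec}, and the left side is an ordinary intersection number.
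\end{proof}

\begin{coro}\label{cor:mult}
Suppose that all marked models of $(\cX,Y,\Theta)$ are good, and that $N$ carries an invariant symplectic form. Then $c(\Theta)=c^\orb$. The correspondence $\Theta$ has inverse $\Theta^\dagger=\iota\circ\Theta^t$, and it intertwines the correspondences defining the two products.
\end{coro}
\begin{proof}
The form reduces the structure group of $N$ to a group with maximal torus $T$. Hence $\Pi(N)=\Pi^\orb(N)$ and $c(\Theta)=c^\orb$. In terms of the product correspondences, this says that $\Theta^\dagger\circ m_Y\circ(\Theta\times\Theta)=m_\orb$ over $X$. Inserting the unit gives $\Theta^\dagger\Theta=\mathrm{id}$.

Let $f_\alpha\colon X_\alpha\to X$ be the coarse sectors, of ages $a_\alpha$. Then $\Theta$ induces a split injection
\[
\bigoplus_\alpha f_{\alpha*}\C[-2a_\alpha]\longrightarrow R\pi_*\C.
\]
The stalks have equal dimensions by Theorem \ref{thm:facts}(2), so this is an isomorphism. Thus $\Theta\Theta^\dagger$ acts as the identity on $R\pi_*\C$. By \cite[Theorem 8.6.7]{CG}, $\End(R\pi_*\C)=H^{BM}_{2d}(Y\times_XY)$. As $\dim Y\times_XY=d$, this is the group of $d$-cycles. Hence $\Theta\Theta^\dagger$ equals the diagonal as a cycle.
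\end{proof}

\section{Chern character of Procesi bundles}\label{sec:procesi}

Here we construct markings from the orbifold Chern character and carry out the tests of Lemma \ref{lem:test}. Fix a model $(V,G,Y)$ with symplectic form $\omega$, and put $H=\C[V]\rtimes G$.

\subsection{The leading term}

A \emph{Procesi bundle} is a vector bundle $P$ on $Y$ with an isomorphism of $\C[V]^G$-algebras $\End P\cong H$, such that $\Ext^{>0}(P,P)=0$, $P^G=\cO_Y$, and $R\Gamma(P\otimes-)$ is an equivalence $D^b(Y)\to D^b(H)$. One always exists \cite{BK}; the condition on $P^G$ is arranged by twisting. Then $\Gamma(P)=\C[V]$, so over the free locus $P$ is the direct image of $\cO_V$. For the groups in Theorem \ref{thm:facts}(4a), the pullback of $\C[V]$ to $Y$ modulo torsion is a Procesi bundle \cite{KV,Hai,BKR}. We call it \emph{standard}.

Suppose that a $G$-invariant vector field on $V$ lifts to $Y$. It lifts to a derivation of $P$, because $\Ext^1(P,P)=0$. Over the free locus, this derivation differs from the natural one by an element of $H=\End P$. So the natural derivation preserves $P$. It follows that $P$ is $Z$-equivariant. The same argument applies locally, to translations along a stratum and dilations transverse to it. Thus near a vector with stabilizer $K$, the bundle $P$ is induced from the pullback of a Procesi bundle on the slice.

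Regard $P$ as a coherent sheaf on $Y\times[V/G]$ supported on the fiber product. For $g\in G$, take its derived restriction to $Y\times V^g$ and weight each eigensheaf of $g$ by its eigenvalue. Let $z_g$ be the cycle of dimension $2n-\age(g)$ of the resulting virtual sheaf. Put $\delta_g=\det(1-g\,|\,V/V^g)$, which is a positive real number.

\begin{defi}
The marking $\Theta_P$ equals $(-i)^{\age(g)}\delta_g^{-1/2}z_g$ on the sector of $g$.
\end{defi}

This construction commutes with products and with passage to slices. For surfaces, such square roots occur in \cite{BG,FT1}.

Let $\ch_g(P)=\sum_\zeta\zeta\ch(P_\zeta)$ be the component at $g$ of the orbifold Chern character, where $P_\zeta$ is the $\zeta$-eigenbundle. The pushforward to $Y$ of the above restriction is the Koszul complex $P\otimes\Lambda^\bullet(V/V^g)^*$. Its support has codimension at least $\age(g)$. By Riemann--Roch for embeddings, its Chern character begins with the class of its cycle. Hence $\ch_g(P)$ vanishes below codimension $\age(g)$. If $\ell_g$ is its term of codimension $\age(g)$, then
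\begin{equation}\label{eq:lead}
\Theta_P(e_C)=\frac{|C|}{|G|}(-i)^{\age(g)}\delta_g^{1/2}\ell_g\quad\text{in }H^*_Z(Y),\qquad g\in C.
\end{equation}

View a representation $\rho$ of $G$ as an $H$-module supported at the origin. Let $Q_\rho$ be its Koszul resolution, and let $S_\rho=P^\vee\otimes_HQ_\rho$. This complex is supported on $F$. By \eqref{eq:lead}, its $n$-cycle has class
\begin{equation}\label{eq:simple}
[S_\rho]=(-i)^n\Theta_P(b_\rho),\qquad b_\rho=\sum_{g\text{ cuspidal}}\chi_\rho(g^{-1})\,\delta_g^{1/2}\,g.
\end{equation}

\begin{prop}\label{prop:isom}
$\Theta_P$ is an isometry from the span of the cuspidal classes onto $A_n(F)$. In particular $A_n(F)\cong H^{2n}(Y)$.
\end{prop}
\begin{proof}
Compute the Euler pairing on both sides of the equivalence:
\[
\Theta_P(b_\rho)\cdot\Theta_P(b_{\rho'})=(-1)^n[S_\rho]\cdot[S_{\rho'}]=\chi(S_\rho,S_{\rho'})=\frac1{|G|}\sum_g\chi_\rho(g^{-1})\chi_{\rho'}(g)\det(1-g).
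\]
The last expression is the orbifold pairing $\langle b_\rho,b_{\rho'}\rangle$. The $b_\rho$ span the cuspidal classes, on which this pairing is nondegenerate. Theorem \ref{thm:facts}(2) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:weyl}
There is $w\in W$ such that the marking $\Phi_w\circ\Theta_P$ is standard on every surface slice.
\end{lemma}
\begin{proof}
On a surface slice, Proposition \ref{prop:isom} shows that $\Theta_P$ differs from the standard marking by an isometry $u$ of $H^2$. Consider the first Chern classes of the multiplicity bundles of the irreducible representations. By \eqref{eq:lead} and $P^G=\cO$, the map $u$ sends those of the standard bundle to those of $P$. The former are the fundamental weights and zero. The two bundles agree off the exceptional curves, so corresponding classes are congruent modulo the root lattice. Thus $u$ preserves the weight lattice and acts trivially on the discriminant group. For an ADE root system, this forces $u$ to lie in the Weyl group. Both markings are invariant under monodromy, so $u$ commutes with it. Take $w=u^{-1}$ on each stratum.
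\end{proof}

\subsection{The case of a nontrivial torus}

For Hilbert schemes, the following relation between fixed points and central characters is due to Vasserot \cite{Vas}. Related results for Calogero--Moser spaces are in \cite{Gor,BoS}, and a Dirac operator is used there in \cite{Ciu}.

\begin{prop}\label{prop:torus}
Let $V=\fh\oplus\fh^*$, and let $T=\C^*$ act with weights $1,-1$. Then $\Theta_P$ preserves the $T$-equivariant triple integrals of the classes $e_C$.
\end{prop}
\begin{proof}
The locus $Y^T$ is symplectic and lies in the isotropic set $F$, so it is finite. Its cardinality is the Euler number of $Y$, which is the number of irreducible characters of $G$. Let $\pm w_1,\dots,\pm w_n$, with $w_k>0$, be the weights at $y\in Y^T$. Let $f_y(g,q)$ be the character of $G\times T$ on $P_y$.

Choose a basis $v_k$ of $\fh$, with dual coordinates $x_k$ on $\fh$ and $x_k'$ on $\fh^*$. On $P\otimes\Lambda^\bullet\fh$, consider the odd invariant operator
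\[
\mathsf D=\sum_k\big(x_k\otimes(v_k\wedge)+x'_k\otimes\iota_{v_k^*}\big),\qquad \mathsf D^2=\mu=\sum_kx_kx'_k.
\]
The function $\mu$ is a moment map for $T$, so it has a nondegenerate Hessian at $y$. Expand $\mathsf D=\mathsf D_0+\mathsf D_1+\cdots$ at $y$, in equivariant coordinates and an equivariant frame. Then
\[
\mathsf D_0^2=0,\qquad[\mathsf D_0,\mathsf D_1]=0,\qquad \mathsf D_1^2+[\mathsf D_0,\mathsf D_2]=\mu_2,
\]
where $\mu_2$ is the quadratic part of $\mu$. So the cohomology of $\mathsf D_0$ is an equivariant graded module over the Clifford algebra of $T_yY$. It is therefore the spinor module tensored with a graded representation of $G\times T$. Hence
\[
\psi_y(g,q)=f_y(g,q)\det(1-gq\,|\,\fh)\Big/\prod_k(1-q^{w_k})
\]
is a virtual character of $G\times T$.

Computing $\chi_T(\cO_y,\cO_{y'})$ on both sides of the equivalence gives
\[
\frac1{|G|}\sum_g\psi_y(g^{-1},q^{-1})\psi_{y'}(g,q)=\begin{cases}1&y=y',\\0&y\ne y'.\end{cases}
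\]
Thus $\psi_y=\pm q^{m_y}\chi_y$, where $y\mapsto\chi_y$ is a bijection onto the irreducible characters. Since $f_y(1,1)=|G|$, the sign is positive and $\prod w_k=|G|/\chi_y(1)$.

Write $q=e^t$ and $a=\age(g)$, and let $s$ be the age of $g$ on $\fh$ alone. Then $\det(1-g\,|\,\fh/\fh^g)=(-i)^ae^{\pi is}\delta_g^{1/2}$. Taking the leading term of $f_y$ at $t=0$ and using \eqref{eq:lead}, we get
\begin{equation}\label{eq:fixed}
\Theta_P(e_C)|_y=\frac{|C|\chi_y(g)}{\chi_y(1)}(-t)^ae^{-\pi is},\qquad e_T(T_yY)=(-t^2)^n\frac{|G|^2}{\chi_y(1)^2}.
\end{equation}
Let $\nu$ be the number of solutions of $g_1g_2g_3=1$ with $g_j\in C_j$. If $\nu\ne0$, then $\sum s_j$ is an integer. Localization and Frobenius's formula for $\nu$ give
\[
\int_Y\prod_j\Theta_P(e_{C_j})=\frac{\nu}{|G|}\;t^{\sum s_j-n}\,(-t)^{\sum(a_j-s_j)-n}.
\]
By \eqref{eq:obs}, each solution contributes the same monomial to $e_T(R)/e_T(V^{g_1,g_2})$. So this is also the orbifold triple integral.
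\end{proof}

\subsection{Dimension four}

The next proof uses first-order deformations of $H$, as in \cite{EtG,GK}. We need it because an abstract ring isomorphism would not identify the particular map $\Theta_P$.

\begin{prop}\label{prop:four}
If $\dim V=4$ and $a=\sum a_ss$ has age one, then $\Theta_P(a)^2=\Theta_P(a\star a)$ in $H^4(Y)$.
\end{prop}
\begin{proof}
We write $\doteq$ for equality up to a nonzero constant depending only on the dimension. Let $\beta\in\Lambda^2V$ be dual to $\omega$. Put $D=\Theta_P(a)$. The form $\omega$ turns its class in $H^1(\Omega^1_Y)$ into a class $\xi\in H^1(T_Y)$, and hence gives a first-order deformation $Y_\varepsilon$. Up to sign, the obstruction $o(E)\in\Ext^2(E,E)$ to deforming a perfect complex $E$ is the contraction of $\xi$ with its Atiyah class \cite{HT}.

\emph{Step 1: a trace formula.} In this step we allow $n=1$ or $2$. Identify $\Ext^\bullet(S_\rho,S_\rho)$ with $(\Lambda^\bullet V\otimes\End\rho)^G$. We claim that
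\begin{equation}\label{eq:trace}
\frac1{|G|}\tr_\rho\big(o(S_\rho)^n\big)\doteq([S_\rho]\cdot D^n)\,\beta^n.
\end{equation}
An endomorphism of a projective $H$-module has the same trace in $\C[V]^G$ on $Y$ as on $V$, as one checks over the free locus. So the two traces with supports of $o(S_\rho)^n$ agree in $H^{2n}_F(\cO_Y)=H^{2n}_0(\cO_V)^G$. Multiply by $\omega^n$ and take residues. The residue on $Y$ is $1/|G|$ times the residue on $V$, and this gives the left side of \eqref{eq:trace}.

On $Y$, the trace of the $n$-th power of the Atiyah class is a universal multiple of the cycle class $\eta\in H^n_F(\Omega^n_Y)$ of $S_\rho$. Since $F$ is isotropic, $\eta\wedge\omega=0$, so $\eta$ is primitive. For a primitive $n$-form $\eta$ and any $n$-form $\zeta$, the pairing induced by $\omega$ satisfies $\langle\zeta,\eta\rangle\omega^n\doteq\zeta\wedge\eta$. Taking $\zeta=D^n$ gives the right side.

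\emph{Step 2: the deformed algebra.} Now let $n=2$. As $\Ext^{>0}(P,P)=0$, the bundle $P$ extends to $Y_\varepsilon$, equivariantly for $G$ and for dilations. Its endomorphism algebra is a flat graded deformation of $H$ with $\deg\varepsilon=2$. Commutators of linear functions are therefore given by $\varepsilon\kappa$ for some $\kappa\in(\Lambda^2V\otimes\C G)^G$. As in \cite[proof of Theorem 1.3]{EtG}, the Jacobi identity forces
\[
\kappa=\kappa_1+\sum_{s\text{ reflection}}c_s\,\beta_s\otimes s.
\]
Here $\kappa_1\in(\Lambda^2V)^G$, $c$ is a class function, and $\beta_s$ is the component of $\beta$ in the plane $V_s=\operatorname{im}(1-s)$.

Let $v\in V$ have stabilizer $K$, and let $\rho$ be a representation of $K$. Lift the Koszul differential of the $H$-module induced from $\rho\otimes\cO_v$, and square it. Up to a universal sign, the resulting obstruction is
\begin{equation}\label{eq:kappa}
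\kappa_1+\sum_{s\in K}c_s\,\beta_s\otimes\rho(s)\in(\Lambda^2V\otimes\End\rho)^K.
\end{equation}
For $K=1$ the corresponding sheaf on $Y$ is a point, which is unobstructed. So $\kappa_1=0$.

If $v$ lies on a stratum of codimension two, then near $v$ the bundle $P$ and the class $\xi$ are pulled back from the surface slice. We may then apply \eqref{eq:trace} with $n=1$. By \eqref{eq:simple} and Proposition \ref{prop:isom},
\[
\sum_{s\in K\smallsetminus1}c_s\chi_\rho(s)\doteq\sum_{s\in K\smallsetminus1}\delta_s^{1/2}a_s\chi_\rho(s)\quad\text{for all }\rho.
\]
Hence $c_s\doteq\delta_s^{1/2}a_s$.

\emph{Step 3: the origin.} Write $\beta_s\wedge\beta_{s'}=m\,\beta^2/2$. Then $m$ is the determinant of the sum map $V_s\oplus V_{s'}\to V$, and also of its symplectic adjoint. Factoring $s^{-1}-s'=(s^{-1}-1)+(1-s')$ through $V_s\oplus V_{s'}$ gives $\det(1-ss')=\delta_s\delta_{s'}m^2$. Moreover $G$ lies in a compact symplectic group, for which $V_s$ and $V_{s'}$ are quaternionic lines. If $\phi$ is the angle between them, then $m=\sin^2\phi\ge0$. Therefore
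\[
\delta_s^{1/2}\delta_{s'}^{1/2}m=\det(1-ss')^{1/2}.
\]
Substitute \eqref{eq:kappa}, with $K=G$, into \eqref{eq:trace}. We obtain
\[
[S_\rho]\cdot D^2\doteq\frac1{|G|}\sum_{s,s'}a_sa_{s'}\det(1-ss')^{1/2}\chi_\rho(ss')=\langle b_\rho,a\star a\rangle\doteq[S_\rho]\cdot\Theta_P(a\star a).
\]
The classes $[S_\rho]$ span $H_4(Y)$. So $D^2=k\,\Theta_P(a\star a)$, with $k$ independent of the model and of $P$. For a product of two surface models, with the product Procesi bundle, the identity holds with $k=1$ and both sides can be nonzero. Hence $k=1$.
\end{proof}

\begin{coro}\label{cor:standard}
The standard markings for surfaces and symmetric groups are good.
\end{coro}
\begin{proof}
Their slices are products of standard marked models. Use induction and Lemma \ref{lem:test}, with Proposition \ref{prop:torus} if $T\ne1$ and Proposition \ref{prop:isom} if $T=1$.
\end{proof}

\section{Wreath products}\label{sec:wreath}

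In this section we construct a good marking on any model $Y$ for $\Gamma\wr\fS_n$. For $m\le n$, let $Y^{(m)}$ be its slice for the parabolic subgroup $\Gamma\wr\fS_m$.

\subsection{The marking}

Let $\cS$ be either $[\C^2/\Gamma]$ or a projective orbifold surface with exactly one orbifold point, of type $\Gamma$. Let $S$ be its minimal resolution, with the standard marking $\Theta_\cS$. Put $\cX_m=[\cS^m/\fS_m]$. The fixed stack of a $k$-cycle on $\cS^k$ is $I\cS$, so
\[
I\cX_m=\Big[\coprod_{\sigma\in\fS_m}(I\cS)^{\{\text{cycles of }\sigma\}}\Big/\fS_m\Big].
\]
Thus sectors are cycle types in which each cycle is labelled by a conjugacy class of $\Gamma$. Applying $\Theta_\cS$ on each cycle defines a correspondence $\Psi$ from $I\cX_m$ to $I[S^m/\fS_m]$. The pair $([S^m/\fS_m],\Hilb^mS)$ has the standard marking $\Theta_{\Hilb}$. For $\cS=[\C^2/\Gamma]$ we define
\[
\Theta^{(m)}=\Phi_1\circ\Theta_{\Hilb}\circ\Psi,
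\]
where $\Phi_1$ is the correspondence from $\Hilb^mS$ to $Y^{(m)}$ of Section \ref{subsec:flop}. Counting dimensions shows that $\Theta^{(m)}$ is a marking.

\begin{lemma}\label{lem:glue}
Each slice of $(Y^{(m)},\Theta^{(m)})$ is a product of some $(Y^{(k)},\Theta^{(k)})$ with standard models of symmetric groups. For a suitable projective $\cS$ and each $m\le n$, there is a marked pair $(\cX_m,\bar Y,\bar\Theta)$ with these local models, whose triple integrals equal those of $\Theta_{\Hilb}\circ\Psi$ on $\Hilb^mS$.
\end{lemma}
\begin{proof}
First let $\cS=[\C^2/\Gamma]$. The universal Poisson deformation of $S$, over $U=H^2(S,\C)$, is the simultaneous resolution of the versal deformation of $\C^2/\Gamma$. Its relative Hilbert scheme $\cY_0$ is a Poisson deformation of $\Hilb^mS$. Let $\cY\to U$ be the corresponding deformation of $Y^{(m)}$. Both are projective over the relative symmetric product of the affine surfaces. Where these surfaces are smooth, $\cY$ and $\cY_0$ agree, because a symmetric group has only one model. They are therefore isomorphic in codimension one. So $\cY$ is the relative Proj of the section algebra of a line bundle $\mathcal L$ on $\cY_0$. This bundle extends the strict transform of an ample exceptional divisor on $Y^{(m)}$.

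Consider a point of the symmetric product at which exactly $k$ of the points are the origin. Near it, $\cY_0$ is the product of the family for $k$ points and a relative Hilbert scheme of smooth surfaces. Locally over the symmetric product, line bundles extend uniquely from the central fiber, since the higher direct images of $\cO$ vanish. So $\mathcal L$ is an exterior product. It is relatively ample on the second factor, as the corresponding divisor on $Y^{(m)}$ is ample. Thus $\cY$ has the same product form, and $\Phi_1$ is locally the product of the correspondence for $k$ points with the identity. This proves the first claim.

By Bertini's theorem, there is a surface of large degree in $\mathbb P^3$ whose only singularity is of type $\Gamma$. Take $\cS$ to be the associated orbifold, and smooth the surface in a general pencil. After a finite base change we have a simultaneous resolution over a disc. Near the singular point, it is induced by an arc in $U$. The local Proj constructions above glue to a smooth proper family over the disc, which agrees with the relative Hilbert scheme over the punctured disc. Let $\bar Y$ be its central fiber. The limit $\bar\Phi$ of the graphs acts by parallel transport, so it preserves products and integrals. By functoriality of specialization, it is locally the product of $\Phi_1$ with the identity. Take $\bar\Theta=\bar\Phi\circ\Theta_{\Hilb}\circ\Psi$.
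\end{proof}

\subsection{Orbifold triple integrals}

The next lemma is a form of the description of symmetric products in \cite{LS,FG,Mat}.

\begin{lemma}\label{lem:psi}
The correspondence $\Psi$ preserves the orbifold triple integrals of the classes $e_C$ if $\cS$ is projective. It preserves them $T$-equivariantly if $\cS=[\C^2/\Gamma]$ and $\Gamma$ is cyclic.
\end{lemma}
\begin{proof}
Both integrals are $1/m!$ times a sum over labelled triples of permutations with $\sigma_1\sigma_2\sigma_3=1$. Each summand is a product over the orbits of $\langle\sigma_1,\sigma_2\rangle$. An orbit defines a connected cover of $\mathbb P^1$, of some genus $h$, with one marked point for each cycle. Let $\gamma_1,\dots,\gamma_r$ represent the labels. By \eqref{eq:obs} and the Riemann--Hurwitz formula, the factor for $[S^m/\fS_m]$ is
\begin{equation}\label{eq:blockS}
\int_Sc_2(S)^h\prod_k\Theta_\cS(e_{\gamma_k}).
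\end{equation}
Lifts of the triple to the wreath product correspond to $\Gamma$-covers of the punctured curve. For a cycle of length $l$ and label $\gamma$, the class $L_g$ is $\frac{l-1}2\C^2+L_\gamma$. Hence the factor for $\cX_m$ is
\begin{equation}\label{eq:blockX}
\int_\cS c_2(\cS)^h+\frac1{|\Gamma|}\sum_{\varphi\ne1}e\Big((h-1)\C^2+\sum_kL_{\gamma_k}\Big).
\end{equation}
The first term is present only if all labels are trivial. The sum is over nontrivial homomorphisms from the fundamental group of the punctured curve to $\Gamma$ with the prescribed local classes.

Let $\cS$ be projective, and let $r'$ be the number of nontrivial labels. Both factors vanish unless $2h+r'=2$. For $(h,r')=(0,2)$ they agree by Proposition \ref{prop:isom}. For $(h,r')=(1,0)$ the sum counts commuting pairs other than $(1,1)$. If $\Gamma$ has $b$ conjugacy classes, the second term of \eqref{eq:blockX} is then $b-1/|\Gamma|$. This equals $\int_Sc_2-\int_\cS c_2$.

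Now let $\Gamma$ be cyclic of order $l$, and use the notation $a_k,s_k$ of \eqref{eq:fixed}. By that formula, both factors vanish unless $\prod\gamma_k=1$. In that case both equal
\[
l^{2h-1}(-t^2)^{h-1}\,t^{\sum s_k}(-t)^{\sum(a_k-s_k)}.\qedhere
\]
\end{proof}

\subsection{The universal polynomials}

\begin{prop}\label{prop:wreath}
The marked models $(Y^{(m)},\Theta^{(m)})$ are good.
\end{prop}
\begin{proof}
Suppose that $\Gamma$ is cyclic. Each of $\Psi$, $\Theta_{\Hilb}$, and $\Phi_1$ preserves the relevant $T$-equivariant triple integrals. For $\Theta_{\Hilb}$, apply Corollaries \ref{cor:standard} and \ref{cor:mult} to the Borel construction. The claim follows by induction from Lemma \ref{lem:test}(1).

Suppose that $\Gamma$ is not cyclic, so that $T=1$. We must compare the constant terms of $\Pi$ and $\Pi^\orb$. Take $\cS$ projective as in Lemma \ref{lem:glue}. Introduce variables $x_{j,l,\gamma}$, where $1\le j\le3$, $l\ge1$, and $\gamma$ is a class of $\Gamma$. For a triple $\bC$ of classes of $\Gamma\wr\fS_m$, let $x^\bC$ have one factor $x_{j,l,\gamma}$ for each cycle of $C_j$ of length $l$ and label $\gamma$. All series below are truncated to $m\le n$. Put
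\[
\mathsf K=\sum_{m\ge0}\sum_\bC\frac{\Pi(Y^{(m)};\bC)(0)}{|\Gamma\wr\fS_m|}\,x^\bC.
\]
For the standard model of $\fS_k$ with $k\ge2$, we have $Z=\mathrm{GL}_2$. Its polynomials can thus be written as $\Pi_{k,\bC}(c_1,c_2)$. For $k=1$ put $\Pi_{1,\bC}=1$. Define
\begin{align*}
\mathsf U_\cS&=\sum_{k\ge1}\frac1{k!}\sum_\bC\int_\cS\Pi_{k,\bC}(T\cS)\prod_{(j,l)}x_{j,l,1},\\
\mathsf U_S&=\sum_{k\ge1}\frac1{k!}\sum_\bC\int_S\Pi_{k,\bC}(TS)\prod_{(j,l)}\Big(\sum_\gamma x_{j,l,\gamma}\Theta_\cS(e_\gamma)\Big).
\end{align*}
Here $\bC$ runs over triples of classes of $\fS_k$, and each product has one factor for each cycle of $C_j$ of length $l$. Define $\mathsf K^\orb$, $\mathsf U^\orb_\cS$, and $\mathsf U^\orb_S$ in the same way from $\Pi^\orb$.

A stratum of $[S^m/\fS_m]$ is given by a partition of the $m$ points into blocks of equal points. A stratum of $\cX_m$ is given by a subset placed at the orbifold point and a partition of the rest. By Theorem \ref{thm:univ} and the exponential formula, the generating series of triple integrals is $\exp\mathsf U_S$ on the Hilbert schemes and $\mathsf K\exp\mathsf U_\cS$ on the manifolds $\bar Y$. The same reasoning applies to \eqref{eq:orbuniv}. Lemmas \ref{lem:glue} and \ref{lem:psi} therefore give
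\[
\mathsf K=\exp(\mathsf U_S-\mathsf U_\cS),\qquad\mathsf K^\orb=\exp(\mathsf U_S^\orb-\mathsf U_\cS^\orb).
\]
By Corollary \ref{cor:standard}, $\Pi_{k,\bC}-\Pi^\orb_{k,\bC}$ is divisible by $c_1$. The class $c_1(S)$ has degree zero on exceptional curves. So only terms with trivial labels and integrand a multiple of $c_1^2$ contribute to $\mathsf U_S-\mathsf U_S^\orb$. Since $\int_Sc_1^2=\int_\cS c_1^2$, we get $\mathsf U_S-\mathsf U^\orb_S=\mathsf U_\cS-\mathsf U^\orb_\cS$. Hence $\mathsf K=\mathsf K^\orb$.
\end{proof}

\section{The hyperk\"ahler resolution theorem}\label{sec:main}

It remains to choose the local markings so that they glue.

\subsection{Compatible markings}

\begin{thm}\label{thm:choice}
One can choose a good marking for every model, compatibly with linear isomorphisms, products, and slices.
\end{thm}
\begin{proof}
We use induction on $\dim V$. The slices determine the marking on non-cuspidal classes. On a reducible model we take the product marking, which is natural because the decomposition is canonical. For an irreducible model, we need a cuspidal part that makes the marking good and is invariant under all automorphisms of the model. We go through Theorem \ref{thm:facts}(4).

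(a) Take the standard marking. It is intrinsic, and it is good by Corollary \ref{cor:standard}.

(b) We first show that a good marking is determined by its non-cuspidal part. By Corollary \ref{cor:mult}, it gives a ring isomorphism $H^*_\orb([V/G])\to H^*(Y)$, and $A_n(F)$ injects into $H^*(Y)$. It suffices to write each cuspidal class as a multiple of a product of non-cuspidal ones.

A class is cuspidal when all its cycles have nontrivial labels. If there are several cycles, multiply the class of one cycle by the class of the remaining ones. The ages add only when the supports are disjoint. If there is one cycle, with label $\gamma$, multiply the class of an $n$-cycle with trivial label by the class of $(\gamma,1,\dots,1)$. In both cases we obtain a positive multiple of the given class.

By induction and Lemma \ref{lem:glue}, the good marking $\Theta^{(n)}$ has the prescribed slices. Uniqueness makes it invariant under automorphisms.

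(c) Take $\Phi_w\circ\Theta_P$ as in Lemma \ref{lem:weyl}. It is good by Proposition \ref{prop:torus} and Lemma \ref{lem:test}(1). Let $\zeta=e^{2\pi i/3}$. On a reflection $s$ of $G_4\cong\mathrm{SL}_2(\mathbb F_3)$, the seven irreducible characters have normalized values
\[
\chi(s)/\chi(1)=1,\ \zeta,\ \zeta^2,\ -\tfrac12,\ -\tfrac\zeta2,\ -\tfrac{\zeta^2}2,\ 0.
\]
These are distinct. By \eqref{eq:fixed}, the class of $s$ generates the localized $T$-equivariant ring. So a good marking is again determined by its slices, and is therefore invariant.

(d) The marking $\Theta'=\Phi_w\circ\Theta_P$ has standard slices. By Propositions \ref{prop:isom} and \ref{prop:four}, it satisfies the conditions of Lemma \ref{lem:test}(2). We modify it to make it invariant under the finite group $\Lambda$ of components of the automorphism group of the model.

Let $R_k$ be the span of the classes of age $k$, and put $R'=R_1\star R_1\subset R_2$. The subspace $R'$ is defined over $\mathbb R$ and is stable under $\iota$. The form $\langle b,\iota b\rangle$ is positive definite on real classes, so the pairing on $R'$ is nondegenerate. The map $\Theta'$ is $\Lambda$-equivariant on $R_1$, hence on $R'$.

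By Theorem \ref{thm:facts}(2), $R_2$ and $A_2(F)$ are isomorphic representations of $\Lambda$. The same is then true of the orthogonal complements of $R'$ and $\Theta'(R')$. Over $\C$, any two nondegenerate invariant symmetric forms on a representation of a finite group are equivalent. So these complements are equivariantly isometric. Redefine $\Theta'$ on $(R')^\perp$ by such an isometry. The new marking is invariant and still satisfies the conditions of Lemma \ref{lem:test}(2).
\end{proof}

\subsection{General case}

We can now prove the results of the introduction.

\begin{thm*}[=Theorems \ref{thm:coh} and \ref{thm:mot}]
Let $\cX$ be a holomorphic symplectic orbifold with a locally projective crepant resolution $Y$. There is a correspondence $\Theta$ from $I\cX$ to $Y$ that is an isomorphism of graded cohomology rings. In the algebraic case it is an isomorphism of graded Chow rings, and in the projective case it is an isomorphism of algebra objects in Chow motives. All coefficients are complex.
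\end{thm*}
\begin{proof}
Fixed loci of symplectic actions of finite groups are symplectic. Their normal bundles thus carry invariant symplectic forms, and the pair $(\cX,Y)$ is admissible. By Lemma \ref{lem:local}, the markings of Theorem \ref{thm:choice} glue to a marking $\Theta$. It is a combination of irreducible components of $Y\times_XI\cX$, so it is algebraic in the algebraic case.

Corollary \ref{cor:mult} gives the following identities of correspondences over $X$:
\[
\Theta^\dagger\Theta=\mathrm{id},\qquad\Theta\Theta^\dagger=\mathrm{id},\qquad m_Y\circ(\Theta\times\Theta)=\Theta\circ m_\orb.
\]
Their supports are proper over each factor, so they act on Chow groups and on cohomology in all degrees. The correspondence $\Theta$ preserves the unit and raises codimension by the age. In the projective case, pushing the three identities forward to the absolute products gives the isomorphism of motives.
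\end{proof}

\section{An Example}\label{sec:example}

Let $G=Q_8\times_{\mathbb Z/2}D_8$ be the group of order $32$ generated by five anticommuting reflections $s_1,\dots,s_5$ of $\C^4$. The quotient has a projective crepant resolution $Y$ by \cite{BS13}, and it falls under case (d).

The classes of age one are $e_j=\{\pm s_j\}$. Those of age two are $e_0=\{-1\}$ and the ten classes $e_{jk}=\{\pm s_js_k\}$. The latter eleven classes are mutually orthogonal, and
\[
e_j\star e_j=2e_0,\qquad e_j\star e_k=2e_{jk},\qquad\langle e_0,e_0\rangle=\tfrac1{32},\qquad\langle e_{jk},e_{jk}\rangle=\tfrac1{16}.
\]
The standard marking on an $A_1$ slice gives $\Theta(e_j)=-\frac i2E_j$, where $E_j$ is the exceptional divisor. Hence $E_j^2=-8\Theta(e_0)$ and $E_jE_k=-8\Theta(e_{jk})$. The classes $E_1^2$ and $E_jE_k$ thus form an orthogonal basis of $H^4(Y)$, with squares $2$ and $4$.

A smooth compact surface $L\subset Y$ is Lagrangian, so its self-intersection is its Euler number. We obtain
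\[
\chi_{\mathrm{top}}(L)=\frac12(E_1^2\cdot L)^2+\frac14\sum_{j<k}(E_jE_k\cdot L)^2.
\]
If $L\cong\mathbb P^2$, the degrees of the $E_j$ on a line have a common absolute value $m$, and the formula reads $3=\frac12m^4+\frac{10}4m^4$. So each exceptional divisor has degree $\pm1$ on such a line.

\end{document}
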